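# Unit roots in Hida families and Clozel's question on vertical Hecke fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Hecke fields of the members of a non-CM Hida family, at fixed level and varying weight, generate an infinite extension of $\mathbb Q$. This answers a question of Clozel in the way Hida conjectured. More precisely, a multiplicative group of rank $r$ contains the $U_p$-eigenvalues of only $O((\ln X)^A)$ members of weight at most $X$, uniformly in the group.

## 1. Introduction

Fix a prime $p$ and an embedding $\overline{\mathbb Q}\subset\overline{\mathbb Q}_p$. Put $q=p$ for odd $p$ and $q=4$ for $p=2$, and let $u=1+q$. Let $\mathcal O$ be the ring of integers of a finite extension of $\mathbb Q_p$, and let $\Lambda=\mathcal O[[T]]$.

Let $\mathbb I$ be a primitive cuspidal Hida family of tame level $N$. It is a domain, finite and torsion-free over $\Lambda$. An *arithmetic point of type $(k,\zeta)$* is an $\mathcal O$-algebra map $P:\mathbb I\to\overline{\mathbb Q}_p$ with $P(1+T)=\zeta u^k$, where $k=k(P)\ge2$ is an integer and $\zeta\in\mu_{p^\infty}$. Let $\mathcal A_s$ be the set of such points with $\zeta^{p^s}=1$.

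Each $P\in\mathcal A_s$ gives a normalized ordinary eigenform $f_P$ of weight $k$ on $\Gamma_1(Nqp^s)$. Its $U_p$-eigenvalue, the *unit root*, is the value $\alpha(P)$ of an element $\alpha\in\mathbb I^\times$. The Hecke field $\mathbb Q(f_P)$ is generated by all Fourier coefficients of $f_P$, so it contains $\alpha(P)$. The family is *CM* if its members have complex multiplication.

**Clozel's question** (see [H1]). When is the compositum of the fields $\mathbb Q(f_P)$, $P\in\mathcal A_s$, a number field?

Hida conjectured that this happens only for CM families. The strong form of his *vertical conjecture* predicts that, in a non-CM family, the $\alpha(P)$ generate an infinite extension as $P$ runs over any infinite subset of $\mathcal A_s$.

### Previous results

Hida [H1, H2] proved the *horizontal* analogue, in which the weight is fixed and $s\to\infty$. In [H3] he treated Hecke eigenvalues away from $p$ in that setting. Stubley [St] applied the horizontal theory to weight one forms. In the vertical direction, Hida [H1] obtained the conclusion only under restrictive extra hypotheses on a member of the family. The growth theorems of Serre [Se], Shin–Templier [ST] and Binder [Bi] concern growing level.

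These horizontal and level-aspect arguments rest on finiteness theorems for Weil numbers of a fixed weight, which do not apply when the weight grows. To my knowledge Clozel's question has remained open.

### New results

**Theorem A.** *Let $\mathbb I$ be non-CM and let $r,s\ge0$. There is a constant $A=A(\mathbb I,r,s)$ such that, for every subgroup $\Gamma\subset\overline{\mathbb Q}^\times$ with $\dim_{\mathbb Q}\Gamma\otimes\mathbb Q\le r$ and every $X\ge3$,*
$$\#\{P\in\mathcal A_s:\ k(P)\le X,\ \alpha(P)\in\Gamma\}\le A(\ln X)^A .$$

**Corollary B.**

1. *The compositum of the $\mathbb Q(f_P)$, $P\in\mathcal A_s$, is a number field if and only if $\mathbb I$ is CM.*
2. *If $\mathbb I$ is non-CM, a number field of degree at most $r$ contains $\alpha(P)$ for at most $A(\ln X)^A$ points $P\in\mathcal A_s$ of weight at most $X$.*
3. *Let $\mathbb I$ be non-CM. Let $\mathcal B\subset\mathcal A_s$ be a set whose number of points of weight at most $X$ is not $O((\ln X)^a)$ for any $a$. Then the $\alpha(P)$, $P\in\mathcal B$, generate a group of infinite rank and an infinite extension of $\mathbb Q(\mu_{p^\infty})$.*

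**Corollary C.** *For each prime $p\ge11$, the coefficients $a_p(f)$ of the newforms $f$ on $\Gamma_1(p)$, of all weights, generate an infinite extension of $\mathbb Q$.*

Corollary B(1) settles Clozel's question. Part (3) proves the strong vertical conjecture for every set that is not polylogarithmically sparse. I do not prove it for the remaining sparse sets.

### The method

A related result appears in the paper of Liu and Wan [LW]. They prove that certain unit root $L$-functions are not rational by showing that their coefficients, which are sums of powers of unit roots, generate an infinite extension of $\mathbb Q$. Their argument uses the fact that a unit root is determined, up to a root of unity, by its valuations above $p$. Consequently a single field has room for very few unit roots.

We work in the weight direction, using the valuations as coordinates. A unit root in $\Gamma$ has height exponential in $k$, but its valuations have height polynomial in $k$. It therefore gives a rational point $(k,n)$ of small height on a $p$-adic analytic hypersurface
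$$\log\alpha(k)=\theta_1n_1+\dots+\theta_rn_r .$$

We count these points by the determinant method of Bombieri–Pila [BP], in the spirit of the Pila–Zannier strategy. The induction on dimension follows the pattern of [PW, BN]. The general $p$-adic counting theorems [CCL, BK] give bounds of the form $X^\varepsilon$, and we do not use them. Our polylogarithmic bound comes from a zero estimate, proved using the Galois action on the horizontal points of the family.

### Facts used

A *Weil number* is an algebraic integer all of whose complex conjugates have absolute value $p^{n/2}$, for a single integer $n\ge0$ called its weight. We use three facts about Hida families.

* **(F1)** For $P\in\mathcal A_s$, the number $\alpha(P)$ is a Weil number of weight $k-1$ or $k-2$. Its degree is at most $\dim S_k(\Gamma_1(Nqp^s))=O(k)$. (Deligne's theorem and newform theory.)
* **(F2)** The number of normalized ordinary eigenforms of weight $2$, level $Nqp^s$ and given character is bounded independently of $s$ and the character. (Hida's control theorem.)
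* **(F3)** Put $K=\mathbb Q(\mu_{p^\infty})$. If $\mathbb I$ is non-CM, then $[K(f_P):K]$ is unbounded as $P$ runs over the arithmetic points of weight $2$. (The horizontal theorem [H1, H2]; the second paper includes $p=2$.)

We also use Bézout's inequality and Chardin's bound [Ch]: on a reduced affine variety over $\mathbb Q$ of pure dimension $e$ and degree $\delta$, the polynomials of degree at most $d$ span a space of dimension at most $\delta\binom{d+e}{e}$.

Throughout, $v$ is the valuation of $\mathbb C_p$ with $v(p)=1$, and $\log$ is the $p$-adic logarithm. The *Gauss valuation* of a polynomial or bounded power series is the infimum of the valuations of its coefficients. A polynomial is *primitive* if this is $0$. A rational vector has *size at most $M$* if it can be written with a common denominator so that the denominator and all numerators have absolute value at most $p^M$.

## 2. Valuations as coordinates

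**Lemma 1.**

*(a) If an algebraic extension $E/\mathbb Q$ has at most $r$ places above $p$, its Weil numbers generate a group of rank at most $r$.*

*(b) Let $\mathcal B\subset\mathcal A_s$ consist of points of weight at most $X$, where $X\ge3$. Suppose their unit roots generate a group of rank $r$. Then there are $P_1,\dots,P_r\in\mathcal B$ such that each $P\in\mathcal B$ satisfies*
$$\log\alpha(P)=\sum_i n_i\log\alpha(P_i)$$
*for some $n\in\mathbb Q^r$ with $(k(P),n)$ of size $O(\ln X)$. The implied constant depends only on $N,p,r,s$.*

*Proof.* Let $\alpha_1,\dots,\alpha_t\in E$ be multiplicatively independent Weil numbers. Suppose $\gamma=\prod\alpha_i^{m_i}$ has valuation $0$ at every place above $p$. Then $\gamma$ is an algebraic unit. Its complex absolute values are all equal, hence equal to $1$. By Kronecker's theorem $\gamma$ is a root of unity, so all $m_i$ vanish.

Thus the vectors $(w(\alpha_i))_{w\mid p}$ are linearly independent. There are therefore places $w_1,\dots,w_t$ above $p$ with $\det(w_j(\alpha_i))\neq0$. This proves (a).

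For (b), choose the $P_i$ so that the $\alpha_i=\alpha(P_i)$ are independent. Choose places $w_j$ of $\overline{\mathbb Q}$ as above, normalized by $w_j(p)=1$. For $P\in\mathcal B$ there is a relation $\alpha(P)^m=\prod\alpha_i^{m_i}$ with $m\ge1$. Then $n_i=m_i/m$ gives the stated identity and solves
$$\sum_i n_i\,w_j(\alpha_i)=w_j(\alpha(P))\qquad(1\le j\le r).$$
By (F1), every entry of this system is a rational number in $[0,X]$ with denominator $O(X)$. Cramer's rule gives the size bound. ∎

## 3. The logarithm of the unit root

In §§3–5 we assume that $\mathbb I$ is non-CM and we fix $\zeta\in\mu_{p^\infty}$. Implied constants may depend on $\mathbb I$ and $\zeta$.

For $f=\sum a_nT^n$ analytic on the open unit disc and rational $\rho>0$, put
$$v_\rho(f)=\min_n\,(v(a_n)+n\rho)=\min_{v(t)\ge\rho}v(f(t)).$$

The ring $\mathbb I$ is local with finite residue field. Choose $\nu\ge1$ such that $\beta=\alpha^\nu$ is $1$ modulo the maximal ideal. Let $F(T,Y)\in\Lambda[Y]$ be the monic minimal polynomial of $\beta$, of degree $b$, and let $\mathsf C(T)$ be its companion matrix.

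Since $\Lambda[\beta]$ is local, $F\equiv(Y-1)^b$ modulo the maximal ideal $\mathfrak m$ of $\Lambda$. Hence $(\mathsf C-1)^b\equiv0\pmod{\mathfrak m}$. Let $\varepsilon$ be the valuation of a uniformizer of $\mathcal O$. For $0<\rho\le1$, the entries of the $n$-th term of the series $\log\mathsf C$ have $v_\rho\ge\lfloor n/b\rfloor\varepsilon\rho-v(n)$. Therefore $\log\mathsf C$ is analytic on the open disc, and
$$v_\rho(\log\mathsf C)\ge-O(1/\rho),\qquad v_\rho(\log(1+T))\ge-O(1/\rho).\tag{1}$$

For series in a new variable $x$, put $v'(\sum a_nx^n)=\inf_n(v(a_n)-n/2)$. The series
$$T(x)=\zeta\exp(x\log u)-1$$
satisfies $v'(T(x))\ge\rho_0:=\min(v(\zeta-1),1/2)>0$. By the same termwise estimate, we can fix an integer $g\ge0$ such that the matrix $B=p^g\log\mathsf C$ satisfies
$$v'\big(B(T(x))\big)\ge0.\tag{2}$$
In particular $B(T(k))$ has integral entries for every integer $k$. If $P$ has type $(k,\zeta)$, then
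$$y(P):=p^g\nu\log\alpha(P)$$
is an eigenvalue of $B(T(k))$.

For $\omega\in\mu_{p^\infty}$, put $T_\omega=\omega(1+T)-1$ and
$$\Delta_\omega(T)=\det\big(B(T)\otimes1-1\otimes B(T_\omega)\big).$$
Thus $\Delta_\omega(t)=\prod(y-y')$, where $y$ runs over the eigenvalues of $B(t)$ and $y'$ over those of $B(t_\omega)$.

The next lemma is the only place where the non-CM hypothesis is used. It is a variant of Hida's rigidity lemma, and its last step follows [H1].

**Lemma 2.** *For some $\omega\in\mu_{p^\infty}$, the function $\Delta_\omega$ is not identically zero.*

*Proof.* Suppose every $\Delta_\omega$ vanishes. Let $D=(1+T)\,d/dT$. This derivation commutes with the substitution $T\mapsto T_\omega$.

*Step 1: one branch has constant logarithmic derivative.* The discriminant of $F$ has finitely many zeros in the open disc. Choose $t_0\in p\mathbb Z_p$ such that no $\omega(1+t_0)-1$ is among them. On a small disc $U$ about $t_0$, the roots of $F(T,Y)$ are analytic functions $\beta_1,\dots,\beta_b$. The roots of each $F(T_\omega,Y)$ are likewise analytic near $t_0$.

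Since $\Delta_\omega=0$, we have $\log\beta_i=\log\beta'$ near $t_0$ for some $i$ and some root $\beta'$ of $F(T_\omega,Y)$. Fix an $i$ that occurs for infinitely many $\omega$, and put $h=D\beta_i/\beta_i$. For these $\omega$ we also have $h=D\beta'/\beta'$.

Consider
$$\Phi(T,Z)=\operatorname{Res}_Y\big(F,\ DF+ZY\partial_YF\big)\in\Lambda[Z].$$
It is nonzero, because its leading coefficient in $Z$ is $\pm F(T,0)\operatorname{disc}F$. Differentiating $F(T_\omega,\beta')=0$ shows that $\Phi(T_\omega,h(T))=0$ near $t_0$, hence on all of $U$.

For each $t\in U(\overline{\mathbb Q}_p)$, the bounded power series $\Phi(\cdot,h(t))$ thus has infinitely many zeros $t_\omega$. By Weierstrass preparation it is zero. Since $\Phi\ne0$, this leaves finitely many possible values of $h(t)$. So $h$ is a constant $\lambda\in\overline{\mathbb Q}_p$.

*Step 2: $\log\alpha(P)$ takes finitely many values in weight $2$.* Let $\mathcal O'$ be the ring of integers of a finite Galois extension of $\operatorname{Frac}\mathcal O$ containing $\lambda$. Let $F_1=\sum_{j=0}^{n}c_jY^j$ be the monic irreducible factor of $F$ over $\mathcal O'[[T]]$ having $\beta_i$ as a root. Its constant term $c_0$ is a unit.

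The polynomial $DF_1+\lambda Y\partial_YF_1$ also vanishes at $\beta_i$, so it equals $n\lambda F_1$. That is, $Dc_j=(n-j)\lambda c_j$. Consequently the functions
$$c_j^{\,n}/c_0^{\,n-j}\qquad\text{and}\qquad\log c_0-n\lambda\log(1+T)$$
are constant.

Suppose $F_1(t,z)=0$. Then $z/c_0(t)^{1/n}$ is a root of one of finitely many fixed monic polynomials. Hence $\log z-\lambda\log(1+t)$ lies in a fixed finite set. The other factors of $F$ are Galois conjugates of $F_1$, so they satisfy the same statement with a conjugate of $\lambda$. At every point of weight $2$ we have $\log(1+t)=2\log u$. This proves the claim of Step 2.

*Step 3: contradiction.* Principal units with the same logarithm differ by an element of $\mu_{p^\infty}$. So all $\alpha(P)$ of weight $2$ lie in one finite extension $K'$ of $K$. Enlarge $K'$ to contain the values of all Dirichlet characters modulo $Nq$.

Every conjugate of $f_P$ over $K'$ has the same weight, level, character and $U_p$-eigenvalue as $f_P$. In particular it is ordinary. By (F2), $[K'(f_P):K']$ is bounded. This contradicts (F3). ∎

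Fix such an $\omega$ and write $\Delta=\Delta_\omega$. A $p$-adic field has only finitely many extensions of degree at most $b$. We can therefore fix a finite extension $L/\mathbb Q_p$ containing $\mathcal O$, $\zeta$ and $\omega$ such that
$$\mathcal Y:=\{(k,y(P)):\ k\ge2,\ P\text{ of type }(k,\zeta)\}\subset\mathbb Z\times\mathcal O_L .$$

## 4. Polynomials on $\mathcal Y$

We show that some polynomials are small on all of $\mathcal Y$, but that no primitive polynomial is extremely small at many points of $\mathcal Y$.

**Lemma 3.** *There are $c\in(0,1]$ and $d_0$ such that, for every $d\ge d_0$, some primitive $Q\in\mathcal O_L[x,y]$ of degree at most $d$ satisfies $v(Q(k,y))\ge cd^2$ for all $(k,y)\in\mathcal Y$.*

*Proof.* Put $J=\lfloor d^2/(2b^2)\rfloor$. Requiring the matrix $Q(x,B(T(x)))$ to vanish modulo $x^J$ imposes $b^2J<\binom{d+2}{2}$ linear conditions over $L$. Take a primitive solution $Q$.

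By (2), the entries of this matrix have $v'\ge-d/2$. Their values at an integer $k$ therefore have valuation at least $(J-d)/2$. The same bound holds for the eigenvalue $Q(k,y)$. ∎

**Lemma 4.** *Let $f$ be analytic on the open unit disc, with $v_{\rho/2}(f)\ge-U$ and $v_\rho(f)\le U$, where $U>0$. Put $Z=4U/\rho$. Consider a set of points with $v(t)\ge\rho$ whose pairwise differences have valuation at most $W$, where $W\ge0$. At most $Z$ of these points satisfy $v(f(t))>U+ZW$.*

*Proof.* Let $t_1,\dots,t_n$ be the zeros of $f=\sum a_iT^i$ in the disc $v(t)\ge\rho$, with multiplicity. Then $n$ is the largest index attaining $v_\rho(f)$. Hence
$$-U\le v(a_n)+n\rho/2\le U-n\rho/2,$$
so $n\le Z$. On this disc, Weierstrass preparation gives
$$v(f(t))=v_\rho(f)+\sum_i\big(v(t-t_i)-\rho\big).$$
If $v(f(t))>U+ZW$, then $v(t-t_i)>W$ for some $i$. For each $i$, at most one point of the set has this property. ∎

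**Lemma 5 (zero estimate).** *There is an integer $A_0\ge1$ with the following property. Let $\delta\ge2$ be an integer and let $R\in\mathcal O_L[x,y]$ be primitive of degree at most $\delta$. Then at most $\delta^{A_0}$ integers $k\le p^\delta$ occur in a pair $(k,y)\in\mathcal Y$ with $v(R(k,y))\ge\delta^{A_0}$.*

*Proof.* Implied constants in this proof are independent of $\delta$ and $R$. Put
$$\mathcal N(T)=\det R\Big(\frac{\log(1+T)}{\log u},\,B(T)\Big).$$
The main task is to find one point where $\mathcal N$ is not too small.

*Step 1: a root of unity.* Fix $a\ge2$ such that the image of the cyclotomic character of $L$ contains $1+p^a\mathbb Z_p$. Let $p^l\le\delta<p^{l+1}$. If $[L':L]\le\delta$, the image for $L'$ contains $1+p^{a+l}\mathbb Z_p$.

Let $\omega$ have order $p^f$, and let $\xi$ be a root of unity of order $p^{a+l+f}$. Then:

$(*)$ For every $L'/L$ of degree at most $\delta$, some $\sigma\in\operatorname{Gal}(\overline L/L')$ satisfies $\sigma\xi=\omega\xi$.

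Put $\rho=\min(\rho_0,v(\xi-1))$, so that $1/\rho=O(\delta)$. By (1),
$$v_{\rho/2}(B)\ge-O(\delta),\qquad v_{\rho/2}(\Delta)\ge-O(\delta),\qquad v_{\rho/2}(\mathcal N)\ge-O(\delta^2).$$
Since $\Delta\ne0$, we also have $v_\rho(\Delta)\le v_1(\Delta)=O(1)$.

*Step 2: a point.* Apply Lemma 4 to $\Delta$, with $U=O(\delta)$ and $Z=O(\delta^2)$, at the points
$$\xi u^j-1,\qquad0\le j\le\lceil Z\rceil+\delta .$$
We may take $W=O(\delta)$. At least $\delta+1$ of these points satisfy $v(\Delta)\le O(\delta^3)$.

Write $R$ by Lagrange interpolation in $x$ at $\delta+1$ corresponding integers $j$. The denominators have valuation $O(\delta^2)$. Since $R$ is primitive, one of the polynomials $R(j,\cdot)\in\mathcal O_L[y]$ has Gauss valuation $\gamma\le O(\delta^2)$. Fix this $j$ and put $t=\xi u^j-1$.

*Step 3: eigenvalues of $B(t)$ are not close to roots of $R(j,\cdot)$.* Let $y$ be an eigenvalue of $B(t)$ and let $y_0$ be a root of $R(j,\cdot)$. Apply $(*)$ to $L'=L(y_0)$. Then $\sigma t=t_\omega$, so $\sigma y$ is an eigenvalue of $B(t_\omega)$.

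Thus $y-\sigma y$ is one of the $b^2$ factors of $\Delta(t)$. Each other factor has valuation at least $-O(\delta)$. Since $\sigma$ is an isometry fixing $y_0$,
$$v(y-y_0)\le v(y-\sigma y)\le O(\delta^3).$$
Now
$$v(R(j,y))=\gamma+\sum_{y_0}\big[v(y-y_0)-\min(0,v(y_0))\big],$$
where the roots are counted with multiplicity. A bracket is $0$ if $v(y_0)<\min(0,v(y))$. Otherwise it is at most $O(\delta^3)$, because $v(y)\ge-O(\delta)$. Hence $v(R(j,y))\le O(\delta^4)$. Multiplying over the eigenvalues $y$ gives
$$v_\rho(\mathcal N)\le v(\mathcal N(t))\le O(\delta^4).$$

*Step 4: conclusion.* Apply Lemma 4 to $\mathcal N$ at the points $T(k)=\zeta u^k-1$ with $2\le k\le p^\delta$. Take $U=O(\delta^4)$ and $W=\delta+2$. All but $O(\delta^5)$ of these points satisfy $v(\mathcal N(T(k)))\le O(\delta^6)$.

The eigenvalues of $B(T(k))$ are integral. So $v(R(k,y))\le v(\mathcal N(T(k)))$ whenever $(k,y)\in\mathcal Y$. Since $\delta\ge2$, a large $A_0$ absorbs the constants. ∎

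## 5. Counting rational points

Let $m=r+1$, and use coordinates $x_0,\dots,x_r$ on $\mathbb A^m$. For $\theta\in\mathcal O_L^r$ put
$$\ell(x)=\theta_1x_1+\dots+\theta_rx_r .$$
For $M,\Pi>0$, call $z\in\mathbb Q^m$ *$(M,\Pi)$-good* if it has size at most $M$ and there is $(k,y)\in\mathcal Y$ with
$$z_0=k,\qquad v(y-\ell(z))\ge\Pi .$$
A good point has $z_0\in\mathbb Z$ and $\ell(z)\in\mathcal O_L$, and all its coordinates have valuation at least $-M$.

**Lemma 6.** *There is an integer $C\ge1$, depending only on $r,c,d_0$, with the following property. Let $V\subset\mathbb A^m_{\mathbb Q}$ be a closed $\mathbb Q$-irreducible variety of dimension $e\ge2$ and degree at most $\delta$. Suppose $x_0$ is transcendental over $\mathbb Q$ in its function field. Let $M\ge2$ and $\kappa\ge H:=(\delta M)^C$ be integers, and put $d=\lceil8\kappa/c\rceil$. Assume that*
$$v(\theta\cdot w)\le\kappa\quad\text{for all nonzero }w\in\mathbb Z^r\text{ with }\max|w_i|\le p^H.\tag{3}$$
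*Then some rational polynomial of degree at most $2d$ vanishes at all $(M,d^2)$-good points of $V$ but does not vanish on $V$.*

*Proof.* Let $S$ be the set of these good points. Suppose, to the contrary, that

$(\dagger)$ every rational polynomial of degree at most $2d$ vanishing on $S$ vanishes on $V$.

We take $C$ large, so that in particular $d\ge\max(d_0,m\delta)$. Exponents $O(1)$ below depend only on $m$.

*Step 1: a parametrization of $V$.* Renumber $x_1,\dots,x_r$ so that $x_0,\dots,x_{e-1}$ is a transcendence basis on $V$. For $j\ge e$, let $G_j(x_0,\dots,x_{e-1},x_j)$ be an irreducible rational polynomial vanishing on $V$. It defines a linear projection of $V$, so its degree is at most $\delta$.

By $(\dagger)$, $G_j$ is, up to a scalar, the only polynomial in these variables of degree at most $\deg G_j$ that vanishes on $S$. Vanishing on $S$ is a linear system in at most $(\delta+1)^m$ unknowns, with integer coefficients bounded by $p^{\delta M}$. By Cramer's rule we may take the coefficient vector of $G_j$ to be integral and of size $(\delta M)^{O(1)}$.

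The product $\prod_{j\ge e}\partial G_j/\partial x_j$ does not vanish on $V$. By $(\dagger)$ it is nonzero at some $z\in S$. Near $z$, the equations $G_j=0$ define a smooth variety of dimension $e$ containing $V$. So they define $V$ there.

Put $x_i=z_i+p^H\tau_i$ for $i<e$. We claim that the formal solution of $G_j=0$ through $z$ has
$$x_j-z_j\in\mathbb Z_p[[\tau_0,\dots,\tau_{e-1}]].$$
Indeed, the expansion of $p^{\delta M}G_j$ about $z$ has coefficients in $\mathbb Z_p$ and no constant term. The coefficient $a$ of $x_j-z_j$ satisfies $v(a)\le(\delta M)^{O(1)}\le H/2$. Substitute $x_j-z_j=aY$ and divide by $a^2$. The result lies in $\mathbb Z_p[\tau,Y]$, has no constant term, and has $Y$-coefficient $1$. The formal implicit function theorem over $\mathbb Z_p$ proves the claim.

For $G\in L[x_0,\dots,x_r]$, write $G^*$ for the resulting bounded power series in $\tau$, and $v(G^*)$ for its Gauss valuation. If $G$ vanishes on $V$, then $G^*=0$. A monomial $\mu$ of degree at most $2d$ has $v(\mu^*)\ge-2dM$.

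*Step 2: the polynomial of Lemma 3 is not too small on $V$.* Let $Q$ be that polynomial, and put $\widetilde Q=Q(x_0,\ell(x))$. We claim that
$$v(\widetilde Q^*)\le6\kappa d.\tag{4}$$

Let $w$ be the tangent vector to $V$ at $z$ whose first $e$ coordinates are $(0,1,0,\dots,0)$. Its other coordinates are $w_j=-(\partial_1G_j/\partial_jG_j)(z)$. So $w$ has size $(\delta M)^{O(1)}\le H$. Clearing denominators and applying (3) gives $v(\ell(w))\le\kappa$. Therefore $\ell^*=\ell(z)+\psi(\tau)$, where
$$\psi\in\mathcal O_L[[\tau]],\qquad\psi(0)=0,\qquad v\big((\partial\psi/\partial\tau_1)(0)\big)\le H+\kappa\le2\kappa .$$

The polynomial $Q$ is primitive and the point $(z_0,\ell(z))$ is integral. Hence $Q(z_0+p^{6\kappa}x,\ \ell(z)+p^{6\kappa}y)$ has Gauss valuation at most $6\kappa d$. Since $\mathbb C_p$ has infinite residue field, there are $\eta_0,\eta_1\in\mathbb C_p$ of valuation at least $6\kappa$ with
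$$v\big(Q(z_0+\eta_0,\ \ell(z)+\eta_1)\big)\le6\kappa d .$$

Set $\tau_0=\eta_0/p^H$ and $\tau_i=0$ for $i\ge2$. Then $\psi-\eta_1$ is an integral power series in $\tau_1$. Its constant term has valuation at least $5\kappa$, and its linear coefficient has valuation at most $2\kappa$. By Hensel's lemma it has a zero with $v(\tau_1)>0$. At this point of the open unit polydisc, $\widetilde Q^*$ takes the value displayed above. This proves (4).

*Step 3: comparison of minors.* Let $\mu_1,\dots,\mu_h$ be monomials of degree at most $2d$ forming a basis for the polynomials of degree at most $2d$ on $V$. Put $h'=\binom{d+e}{e}$. Chardin's bound gives $h\le2^m\delta h'$.

By $(\dagger)$ there are points $z^{(1)},\dots,z^{(h)}\in S$ such that the matrix $\mathsf E=(\mu_i(z^{(l)}))_{i,l}$ is invertible. Clearing denominators in each column gives an integer matrix with entries bounded by $p^{2dM}$. Also $h\le(2d+1)^m\le p^{2dm}$, so $h!\le p^{2dmh}$. Therefore
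$$v(\det\mathsf E)\le(2M+2m)dh .$$
The entries of $\mathsf E$ have valuation at least $-2dM$. By Jacobi's formula for complementary minors, every minor of $\mathsf E^{-1}$ has valuation at least $-(4M+2m)dh$.

Consider the $h'$ polynomials
$$Q_n=\widetilde Q\prod_{i<e}(x_i-z_i)^{n_i},\qquad n\in\mathbb Z_{\ge0}^e,\quad|n|\le d .$$
They have degree at most $2d$. Let $\mathsf G$ be the matrix whose rows are the coefficient sequences of the $Q_n^*$. Let $\mathsf M$ be the analogous matrix for the $\mu_i^*$, and let $\mathsf V=(Q_n(z^{(l)}))_{n,l}$. Expanding each $Q_n$ in the basis $\mu_i$ on $V$ gives
$$\mathsf G=\mathsf V\,\mathsf E^{-1}\,\mathsf M .$$

Lemma 3 and the definition of a good point give $v(\widetilde Q)\ge cd^2$ on $S$. So the entries of $\mathsf V$ have valuation at least $cd^2-dM$. Those of $\mathsf M$ have valuation at least $-2dM$. By Cauchy–Binet, every $h'\times h'$ minor of $\mathsf G$ has valuation at least
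$$h'd\,\big(cd-3M-2^m(4M+2m)\delta\big).\tag{5}$$

On the other hand, $Q_n^*=p^{H|n|}\tau^n\widetilde Q^*$. Divide $\widetilde Q^*$ by a coefficient of least valuation. The reduction of the quotient is a nonzero power series over the residue field of $L$. Its multiples by the distinct monomials $\tau^n$ are linearly independent. So by (4), some $h'\times h'$ minor of $\mathsf G$ has valuation at most
$$h'(Hd+6\kappa d)\le7\kappa dh'.$$

Comparing with (5), we obtain
$$8\kappa\le cd\le7\kappa+3M+2^m(4M+2m)\delta .$$
Since $\kappa\ge(\delta M)^C$ and $\delta M\ge2$, this is false for large $C$. ∎

**Proposition 7.** *For every $r\ge0$ there is an integer $A_r\ge1$ such that, for all $\theta\in\mathcal O_L^r$ and all integers $M\ge2$, the $(M,M^{A_r})$-good points have at most $M^{A_r}$ distinct values of $z_0$.*

*Proof.* For $r=0$, apply Lemma 5 with $R=y$ and $\delta=M$.

Let $r\ge1$ and put $a=A_{r-1}$. Start with $\delta_m=1$, and define for $e=m,m-1,\dots,2$:
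$$H_e=(\delta_eM)^C,\qquad\kappa_e=(3H_e)^a+2H_e,\qquad d_e=\lceil8\kappa_e/c\rceil,\qquad\delta_{e-1}=2d_e\delta_e .$$
All these numbers are bounded by a fixed power of $M$. We can therefore choose $A_r$, independent of $M$ and $\theta$, so that $M^{A_r}$ exceeds every $d_e^2$ and exceeds $m\delta_1+(2\delta_1)^{A_0}$. Below, "good" means $(M,M^{A_r})$-good.

*Case 1: condition (3) fails for some pair $(H,\kappa)=(H_e,\kappa_e)$.* Let $w$ violate it. After renumbering, $w_r\neq0$. For a good point $z$ put
$$z'=\big(z_0,\ z_1-z_rw_1/w_r,\ \dots,\ z_{r-1}-z_rw_{r-1}/w_r\big).$$
This vector has size at most $M+H+1\le3H$. Let $\ell'$ be the linear form attached to $(\theta_1,\dots,\theta_{r-1})$. Then
$$v\big(\ell(z)-\ell'(z')\big)=v\big((z_r/w_r)\,\theta\cdot w\big)\ge\kappa-M-H\ge(3H)^a .$$
So $z'$ is $(3H,(3H)^a)$-good for $\ell'$. By induction there are at most $(3H)^a\le M^{A_r}$ values of $z_0$.

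*Case 2: condition (3) holds for every pair $(H_e,\kappa_e)$.* Begin with $\mathbb A^m$. Suppose the good points not yet discarded lie on $\mathbb Q$-irreducible varieties of dimension $e\ge2$ and total degree at most $\delta_e$.

If $x_0$ is algebraic over $\mathbb Q$ on one of these varieties, its rational points have at most one value of $z_0$. Discard such varieties, which accounts for at most $\delta_e$ values. Cut each remaining variety by the polynomial from Lemma 6. By Bézout's inequality, the remaining good points lie on varieties of dimension $e-1$ and total degree at most $\delta_{e-1}$.

After discarding at most $m\delta_1$ values of $z_0$ in all, we reach a union of curves of total degree at most $\delta_1$. Put $\delta=2\delta_1$, and note that $\delta\ge M$. On this union, the polynomials of degree at most $\delta$ span a space of dimension at most
$$\delta_1(\delta+1)<\binom{\delta+2}{2}.$$
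Hence there is a primitive $R\in\mathcal O_L[x,y]$ of degree at most $\delta$ such that $R(x_0,\ell(x))$ vanishes on the union.

Let $z$ be a remaining good point, with associated pair $(k,y)\in\mathcal Y$. Then $k\le p^M\le p^\delta$. Since $R(k,\ell(z))=0$, we have $v(R(k,y))\ge M^{A_r}\ge\delta^{A_0}$. By Lemma 5 there are at most $\delta^{A_0}$ such $k$. The total number of values of $z_0$ is at most $m\delta_1+\delta^{A_0}\le M^{A_r}$. ∎

## 6. Proofs of the main results

**Proof of Theorem A.** There are $p^s$ choices of $\zeta$, and the number of points of any given type $(k,\zeta)$ is bounded. So it suffices to fix $\zeta$ and count weights.

Apply Lemma 1(b) to the set of points of type $(k,\zeta)$ with $k\le X$ and $\alpha(P)\in\Gamma$. Their unit roots generate a group of some rank $r'\le r$. Put $\theta_i=y(P_i)\in\mathcal O_L$. Each point $P$ in the set gives a vector $z=(k(P),n)$ of size at most $M=O(\ln X)$, with $y(P)=\ell(z)$ exactly. By Proposition 7 there are at most $M^{A_{r'}}$ weights. No constant depends on $\Gamma$. ∎

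**Proof of Corollary B.** Part (2) follows from Theorem A and Lemma 1(a).

In (3), the rank is infinite by Theorem A. A finite extension of $\mathbb Q(\mu_{p^\infty})$ has finitely many places above $p$. By Lemma 1(a), it cannot contain all the $\alpha(P)$.

For (1), the non-CM case is (3) with $\mathcal B=\mathcal A_s$. The CM case is classical (see [H1]). The $f_P$ are then theta series of algebraic Hecke characters of bounded conductor of one imaginary quadratic field. These characters form a finitely generated group, and their values lie in one number field. ∎

**Proof of Corollary C.** There is a non-CM family of tame level $1$. For $p\neq13$, the curve $X_0(p)$ has positive genus. A weight $2$ newform on $\Gamma_0(p)$ is non-CM and has $a_p=\pm1$, so we take the family through it. For $p=13$, take the family through the discriminant form, which is ordinary because $\tau(13)=-577738$ is prime to $13$.

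The member of type $(k,1)$ has level $p$. Its character is nontrivial unless $k$ lies in one residue class modulo $p-1$, and when the character is nontrivial the form is new. Apply Corollary B(3) to these members. ∎
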